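\documentclass[10pt,reqno]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\one}{\mathbf 1}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\sK}{\mathsf K}
\newcommand{\sF}{\mathsf F}
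\newcommand{\ft}{\mathfrak t}
\newcommand{\fz}{\mathfrak z}
\newcommand{\bk}{\mathbf k}
\newcommand{\HS}{\mathrm{HS}}

\title{Normal Heat Conduction in Three-Dimensional\\ Disordered Harmonic Crystals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a cube of side $N$ in a pinned harmonic crystal on $\Z^3$, with Langevin heat baths at two opposite faces and Hamiltonian dynamics everywhere else. We study a class of crystals with finite-range springs, two oscillators per site and independent bounded random pinning constants. Keeping all parameters fixed as $N\to\infty$, we prove: (i) The finite-size thermal conductivity is bounded below by a positive constant with probability at least $1-N^{-2}$. (ii) Its expectation is bounded above uniformly in $N$. Thus the stationary heat current per unit area is of order $1/N$, as Fourier's law requires.
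\end{abstract}

\tableofcontents

\section{Introduction}

Deriving Fourier's law from Hamiltonian dynamics is a long-standing problem of mathematical physics; see the survey of Bonetto, Lebowitz and Rey-Bellet \cite{BLR}. Its first part concerns the order of the current. If a cube of side $N$ is placed between two heat baths, the stationary current per unit area should be of order $1/N$. This property is called \emph{normal conduction}.

Harmonic crystals are the simplest models of a solid. Without disorder the current does not decay with $N$, as Rieder, Lebowitz and Lieb showed for the chain \cite{RLL}. In one dimension, disorder localizes the normal modes, and the remaining current depends on the boundary conditions and on the baths \cite{CL,Dh}. For example, Ajanki and Huveneers \cite{AH} proved an $N^{-3/2}$ law for the unpinned chain with random masses and fixed ends. A finite positive conductivity has been obtained when stochastic forces act throughout the bulk \cite{BLL,BBO,Be}. Without such forces, Lukkarinen and Spohn \cite{LS} derived a linear Boltzmann equation in a limit of vanishing disorder.

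For \emph{pinned} crystals with fixed disorder, the heuristic and numerical study of Chaudhuri, Kundu, Roy, Dhar, Lebowitz and Spohn \cite{CKR} suggests the following picture.
\begin{enumerate}[(i)]
\item In dimensions one and two the crystal is a heat insulator.
\item In dimension three it can conduct normally, with neither anharmonicity nor bulk noise.
\end{enumerate}
The heat current is a frequency integral of transmission coefficients of random Schr\"odinger operators. Hence (ii) requires a quantitative form of delocalization at fixed disorder, together with an upper bound on transport at all frequencies.

There has been much recent progress on delocalization. A preprint of OpenAI \cite{OA1} proves absolutely continuous spectrum for the weakly disordered Anderson model in dimensions $d\ge3$. Using its estimates, Gao \cite{Ga} proposes a proof of quantum diffusion and of a positive Kubo conductivity in an energy interval. These results concern an isolated infinite system. To our knowledge, (ii) has not been proved for any disordered crystal between heat baths.

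In this paper we prove (ii) for a class of crystals with unit masses, positive springs and independent bounded pinning constants. The class is chosen to make the problem tractable: each atom has many neighbors and carries a side oscillator with a truncated Cauchy pinning constant. We determine the order of the current. We do not prove that the finite-size conductivity converges, and we do not treat the nearest-neighbor binary alloy simulated in \cite{CKR}.

Our basic object is the unitary scattering matrix $S$ between absorbing sites, called ports. A Cauchy distributed potential can be regarded as a port that is later closed by a reflector with a uniform random phase; compare \cite{Ll,Bu}. When ports are closed one at a time, $S$ is a martingale, and $T_{ab}=|S_{ab}|^2$ satisfies
\begin{equation}\label{starmesh}
\E\, T'_{ab}=T_{ab}+\frac{T_{ax}T_{xb}}{1-|S_{xx}|^2},\qquad a\neq b .
\end{equation}
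The right side is the star--mesh transformation of an electrical network, which preserves effective conductances. We keep this quadratic drift exactly, and bound the martingale part by unitarity and a stopping time argument. This way of treating squared resolvent entries along a flow was developed for band matrices by Dubova and Yang \cite{DY} and by Yau and Yin \cite{YY}.

Several further ideas come from earlier work. The port formalism and the identities in Lemma \ref{lem:close} appear in OpenAI's work on two-dimensional localization \cite{OA2}. From \cite{OA1} we take the plan of propagating a comparison of Laplacians together with fourth moments of rows. The idea of closing a bad region only after regularized projection weights have been made small is also from there. Elimination in random order, analyzed by the matrix Freedman inequality, is due to Kyng and Sachdeva \cite{KS}, and the induction on scales follows the pattern of \cite{FS,DK}.

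We do not use any theorem of \cite{OA1,OA2,Ga} as an input. Two observations keep our induction short. First, a sparse random set of ports forces the resolvent to decay, whether or not the medium is metallic. This confines the effect of rare bad regions. Second, the final scattering matrix does not depend on the order of closing, so each matrix entry can be estimated in an order designed for that entry.

\section{The model and main results}

\subsection{Harmonic crystal model}

We write $|x|$ for the maximum norm and $\Lambda(z,L)=\{x:|x-z|\le L\}$. Let $n$ be a large integer, $W=n^{100}$, and $v_1,\dots,v_n\in\Lambda(0,W)\subset\Z^3$. Define
\[
(\sK\psi)(x)=n^{-1/2}\sum_{j=1}^n\big(\psi(x+v_j)+\psi(x-v_j)\big),
\]
and let $\mathsf s(x)$ be the convolution kernel of $(\sK-i)(\sK+i)^{-1}$ on $\Z^3$.

\begin{definition}[Admissible springs]
The vectors $v_j$ are admissible if the $2n$ vectors $\pm v_j$ are distinct and
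\begin{gather}
|\mathsf s(0)|\le\tfrac15,\qquad \max_{x\ne0}|\mathsf s(x)|^2\le n^{-1/3},\qquad \min_j|\mathsf s(v_j)|^2\ge\tfrac1{10n},\label{adm1}\\
\frac1n\sum_j(1-\cos \bk\cdot v_j)\ge10^{-3}|\bk|^2,\qquad \bk\in[-\pi,\pi]^3.\label{adm2}
\end{gather}
\end{definition}

\begin{lemma}\label{lem:typical}
Independent uniform points $v_1,\dots,v_n$ of $\Lambda(0,W)$ are admissible with probability tending to one as $n\to\infty$.
\end{lemma}

This lemma is proved in Section \ref{sec:typical}. From now on the $v_j$ are fixed and admissible. The bulk of the sample and its two contacts are
\[
\Sigma=\{1,\dots,N\}\times\Z_N^2,\qquad \partial_1=\{1-W,\dots,0\}\times\Z_N^2,\qquad \partial_2=\{N+1,\dots,N+W\}\times \Z_N^2 .
\]
Put $\partial=\partial_1\cup\partial_2$. Each $x\in\Sigma\cup\partial$ carries an atom with scalar displacement $q_x$, and $q_x=0$ at the other sites of $\Z\times\Z_N^2$. Each $x\in\Sigma$ also carries a side oscillator with displacement $q'_x$. All masses equal one. The potential energy is
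\[
\mathcal U=\frac1{2\sqrt n}\sum_{x,j}(q_x-q_{x+v_j})^2+\frac12\sum_{x\in\Sigma}\Big[(q_x-q'_x)^2+k_xq_x^2+k'_xq_x'^2\Big]+\frac12\sum_{x\in\partial}(\omega_0^2-2\sqrt n)\,q_x^2,
\]
where
\[
k_x=\omega_0^2-2\sqrt n-1+\xi_x,\qquad k_x'=\omega_0^2-1+\xi'_x .
\]
The variables $\xi_x,\xi'_x$ are independent. For a parameter $w\in(0,\frac12)$, $\xi_x$ is uniform on $[-w,w]$, and $\xi'_x$ is standard Cauchy conditioned on $[-w^{-2},w^{-2}]$. We assume $\omega_0^2\ge w^{-2}+2\sqrt n+3$. All spring and pinning constants then lie in a fixed compact subset of $(0,\infty)$.

The bulk follows Newton's equations. An atom in $\partial_i$ feels, in addition, the Langevin force $-\gamma\dot q_x+\sqrt{2\gamma\Theta_i}\,\dot B_x$, where the $B_x$ are independent Brownian motions and $\Theta_1>\Theta_2>0$. Let $J_N$ be the stationary energy current from the first bath to the second, for a given realization of the disorder. The finite-size conductivity is
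\[
\kappa_N=\frac{J_N/N^2}{(\Theta_1-\Theta_2)/N}.
\]

At frequency $\omega$ put $E=\omega^2-\omega_0^2$. Eliminating the side oscillators gives the following matrix on $\Sigma\cup\partial$:
\begin{equation}\label{Homega}
H_\omega=-\sK-E+V\one_\Sigma-i\gamma\omega\one_\partial,\qquad V_x=\xi_x+\frac1{E-\xi'_x}.
\end{equation}
The classical formula for the current in a harmonic network \cite{CL,DR} reads
\begin{equation}\label{landauer}
J_N=\frac{\Theta_1-\Theta_2}{2\pi}\int_0^\infty\cT(\omega)\,d\omega,\qquad \cT(\omega)=4\gamma^2\omega^2\,\|\one_{\partial_1}H_\omega^{-1}\one_{\partial_2}\|_\HS^2 .
\end{equation}
Undamped normal modes, if there are any, vanish on $\partial$ and do not affect the current.

\subsection{Main results}

\begin{theorem}[Normal conduction]\label{thm:main}
Let $n$ be sufficiently large and let $v_1,\dots,v_n$ be admissible. There is $w_0>0$ such that the following holds for all $w<w_0$, all $\omega_0$ as above and all $\gamma>0$. There are constants $c,C>0$ such that, for all large $N$,
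\[
\P(\kappa_N\ge c)\ge1-N^{-2}\qquad\text{and}\qquad \E\,\kappa_N\le C .
\]
In particular, $0<\liminf\E\kappa_N\le\limsup\E\kappa_N<\infty$, and $\liminf\kappa_N\ge c$ almost surely.
\end{theorem}

\begin{theorem}[Transmission estimates]\label{thm:trans}
Under the same assumptions, for all large $N$:
\begin{enumerate}[(i)]
\item $\P(\cT(\omega)<cN)\le CN^{-3}$ whenever $|\omega^2-\omega_0^2|\le w$;
\item $\int_0^\infty\E\,\cT(\omega)\,d\omega\le CN$.
\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The upper bound follows from (ii) and \eqref{landauer}. By (i), Fubini's theorem and Markov's inequality, with probability at least $1-2CN^{-3}$ we have $\cT\ge cN$ on at least half of the frequency interval in (i). This gives the lower bound. The last assertion follows from the Borel--Cantelli lemma.
\end{proof}

Part (ii) of Theorem \ref{thm:trans} is proved in Section \ref{sec:upper}. Most of the paper concerns part (i).

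For $\im\fz>0$, let $\mathrm C_\fz$ be the Cauchy law with density $\im\fz/(\pi|v-\fz|^2)$. The only role of the side oscillators is to provide the following fact. For every fixed $E_1$, as $w\to0$,
\begin{equation}\label{nearC}
\frac{d\,\mathrm{Law}(V_x)}{d\,\mathrm C_\fz}=1+O(w)\quad\text{uniformly on $\mathbb R$},\qquad \fz=\frac1{E-i},\quad |E|\le E_1 .
\end{equation}
Indeed, without truncation $1/(E-\xi'_x)$ has law $\mathrm C_\fz$. The truncation removes only values in $[-2w^2,2w^2]$, and adding $\xi_x$ averages the density over an interval of length $2w$. For $|E|\le w$, \eqref{nearC} also holds with $\fz=i$.

\subsection{Ports and the closing flow}

\begin{definition}[Ports and networks]
Let $\Omega$ be a finite set of sites and $O$ a set of ports. Let $H(\Omega,O)$ be the restriction of $-\sK-E+V$ to $\Omega$, with $V_x$ replaced by $-i$ for $x\in O$. Put
\[
G=G(\Omega,O)=H(\Omega,O)^{-1},\qquad S_{ab}=\delta_{ab}+2iG_{ab}\quad(a,b\in O\cap\Omega).
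\]
Define $T_{ab}=|S_{ab}|^2\one(a\ne b)$ and $\tau_a=\sum_bT_{ab}$. The energy of a real function $g$ on the ports is
\[
\cE(g)=\frac12\sum_{a,b}T_{ab}(g_a-g_b)^2 .
\]
Closing a port $x$ means removing $x$ from $O$, that is, restoring the value $V_x$.
\end{definition}

A null vector of $H(\Omega,O)$ vanishes on $O$, so it is also a null vector of $H(\Omega,\emptyset)$. Hence all these inverses exist almost surely when the $V_x$ are independent and have densities. The Ward identity $\im G=G^*\one_OG$ shows that $S$ is symmetric and unitary. Consequently $\tau_a=1-|S_{aa}|^2$ and
\begin{equation}\label{trace}
\cE(g)=\tr(\sF^2-\sF S\sF S^*),\qquad \sF=\diag(g-\text{const}).
\end{equation}
We use the same symbol for a quadratic form and for its bilinear form.

\begin{lemma}[Closing a port]\label{lem:close}
Let $x$ be a port with $\tau_x>0$. Put $u=(S_{bx})_{b\ne x}$, $e^{i\theta_x}=(V_x+i)/(V_x-i)$ and $\zeta=(e^{-i\theta_x}-S_{xx})^{-1}$. After $x$ is closed,
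\begin{equation}\label{closeS}
S'_{ab}=S_{ab}+\zeta u_au_b,\qquad \cE'(g)=\min_{g_x}\cE(g)+\cN_x(g).
\end{equation}
The minimum is attained at $m_x(g)=\tau_x^{-1}\sum_bT_{xb}g_b$. The form $\cN_x$ is real-linear in $\zeta$, and
\begin{equation}\label{noise}
|\cN_x(g,h)|\le2|\zeta|\sqrt{\cV_x(g)\cV_x(h)},\qquad \cV_x(g)=\sum_bT_{xb}\big(g_b-m_x(g)\big)^2 .
\end{equation}
If $V_x$ has law $\mathrm C_i$, then $\E\zeta=0$ and $\E|\zeta|^2=1/\tau_x$. In that case, for any set $Y\ni x$ of ports and any vector that transforms by $\psi'_b=\psi_b+\zeta\psi_xu_b$,
\begin{equation}\label{super}
\E\,\cE'(g)\le\cE(g),\qquad \E\sum_{b\in Y\setminus x}|\psi'_b|^2\le\sum_{b\in Y}|\psi_b|^2 .
\end{equation}
\end{lemma}

\begin{proof}
The rank-one resolvent formula gives $G'_{ab}=G_{ab}+2i\zeta G_{ax}G_{xb}$, and hence the formula for $S'$. Let $S_\circ$ be $S$ with row and column $x$ deleted, and let $\sF=\diag(g-g_x)$. By \eqref{trace},
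\[
\cE'(g)-\cE(g)=-2\re\big[\zeta\,(\sF u)^{\top}S_\circ^*(\sF u)\big]-|\zeta|^2(u^*\sF u)^2 .
\]
The last term vanishes when $g_x=m_x(g)$. This proves \eqref{closeS}, and \eqref{noise} follows from $\|S_\circ\|\le1$. If $V_x$ is standard Cauchy, then $\theta_x$ is uniform, and the moments of $\zeta$ follow from its geometric series. These imply \eqref{super}.
\end{proof}

The columns of $G$, restricted to the ports, transform like $\psi$. If $\tau_x=0$, then $u=0$ and nothing changes at the other ports. Closing a set $\cH$ of ports adds to $S$ the matrix
\begin{equation}\label{closeset}
S_{\cdot\cH}\big(\diag(e^{-i\theta})-S_{\cH\cH}\big)^{-1}S_{\cH\cdot}\,.
\end{equation}
In Section \ref{sec:upper} only, a port $a$ carries a general value $\bar\fz_a$ in place of $-i$, and $S_{ab}=\delta_{ab}+2i(\im\fz_a\im\fz_b)^{1/2}G_{ab}$. By an affine change of variables, the statements about $S$ and $\cE$ remain true, with $\mathrm C_{\fz_x}$ in place of $\mathrm C_i$.

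\subsection{The estimate on a torus}

Let $\TT=\Z_{4N}\times\Z_N^2$ and $|E|\le n^{-2}$. Divide $\TT$ into four consecutive slabs $\Omega_1,\Sigma',\Omega_2,\Sigma''$ of thickness $N$. Let the $V_x$ be independent. On $\Omega_1\cup\Omega_2$ they are standard Cauchy. On $\Sigma'\cup\Sigma''$ their densities relative to $\mathrm C_i$ lie in $[1-\delta,1+\delta]$.

\begin{proposition}\label{prop:torus}
If $n$ is large, $\delta\le\delta(n)$ and $N\ge N(n)$, then with probability at least $1-10N^{-6}$,
\[
\|\one_{\Omega_1}G(\TT,\Omega_1\cup\Omega_2)\one_{\Omega_2}\|_\HS^2\ge cN .
\]
\end{proposition}

\begin{lemma}[Change of contacts]\label{lem:contact}
Let $Y=Y_1\sqcup Y_2$, and let $H,H'$ be invertible complex symmetric matrices with $-\im H,-\im H'\ge c\one_Y$. Suppose $\Delta=H'-H$ is supported on $(Y_1\times Y_1)\cup(Y_2\times Y_2)$. Then
\[
\|\one_{Y_1}H'^{-1}\one_{Y_2}\|_\HS\le(1+\|\Delta\|/c)^2\,\|\one_{Y_1}H^{-1}\one_{Y_2}\|_\HS .
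\]
\end{lemma}

\begin{proof}
The compressions $g,g'$ of the two inverses to $Y$ have norm at most $1/c$, and $g'=(1-g'\Delta)g=g(1-\Delta g')$. Since $\one_{Y_1}$ commutes with $\Delta$, we get $[\one_{Y_1},g']=(1-g'\Delta)[\one_{Y_1},g](1-\Delta g')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:trans}(i)]
Put independent copies of the potential \eqref{Homega} on $\Sigma'$ and $\Sigma''$. By \eqref{nearC}, Proposition \ref{prop:torus} applies if $w$ is small. Let $H'=H(\TT,\Omega_1\cup\Omega_2)$. Let $H$ be the direct sum of the two copies of $H_\omega$, whose contacts lie in $\Omega_1\cup\Omega_2$, and of $-i$ on the remaining sites. Lemma \ref{lem:contact} shows that the two transmissions satisfy $\cT'+\cT''\ge2cN$ with probability at least $1-10N^{-6}$, for a new constant $c>0$. They are independent, so $\P(\cT<cN)^2\le10N^{-6}$.
\end{proof}

\subsection{Strategy of the proof of Proposition \ref{prop:torus}}\label{sec:strategy}

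We close the ports in stages $A_0\supset A_1\supset\cdots$. Write the law of $V_x$, for $x\in\Sigma'\cup\Sigma''$, as $(1-\delta)\mathrm C_i$ plus a remainder. Let $A_0$ consist of $\Omega_1\cup\Omega_2$ and of the sites at which the Cauchy component is selected. Define
\[
\alpha=10^9,\qquad L_0=W^{200},\qquad L_{k+1}=L_k^\alpha,\qquad \ell_k=L_k^{1/100},\qquad \varepsilon_k=L_k^{-1/\alpha},
\]
\[
b_0=\tfrac14,\qquad b_{k+1}=b_k+\varepsilon_k^{1/1000},\qquad \sigma_{k+1}=\sigma_k-\varepsilon_k^{1/1000}.
\]
Here $\sigma_0\in(0,1]$ is an absolute constant fixed in Section \ref{sec:initial}. For large $n$ we have $b_k\le1/3$ and $\sigma_k\ge\sigma_0/2$ for all $k$. The last level $k_*$ is defined by $L_{k_*+1}\le N<L_{k_*+2}$.

Let $D_Y(\Phi)$ be the sum of $(\Phi_x-\Phi_y)^2$ over the nearest-neighbor edges contained in $Y$. For $\Lambda=\Lambda(z,L_k)$, define the core and the boundary layer by
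\[
\Lambda^\circ=\Lambda(z,L_k-3\ell_k),\qquad \Lambda^\partial=\Lambda\setminus\Lambda(z,L_k-5\ell_k).
\]

\begin{definition}[Good points]
A point $z$ is $k$-good if the following conditions hold for $\Lambda=\Lambda(z,L_k)$. Otherwise it is $k$-bad.
\begin{enumerate}[(G1)]
\item For every rectangle $\Omega\subset\Lambda$ and $|x-y|\ge\ell_k$, we have $|G(\Omega,A_k)_{xy}|\le\exp(-\log^3L_k)$.
\item The cube $\Lambda(z,\ell_k)$ contains a point of $A_k$.
\item If $z\in A_k$, the network of $(\Lambda,A_k)$ satisfies $|S_{zz}|\le b_k$ and $\max_bT_{zb}\le\varepsilon_k$.
\item For every $\Phi:\Lambda\to\mathbb R$ there is $F:\Lambda\to\mathbb R$, equal to $\Phi$ on $A_k\cap\Lambda$ and on the boundary sites of $\Lambda$, such that
\[
\sigma_kD_\Lambda(F)\le\cE^\circ(\Phi)+\ell_k^{10}D_{\Lambda^\partial}(\Phi)+L_k^{-1}D_\Lambda(\Phi).
\]
Here $\cE^\circ$ is the part of the energy of $(\Lambda,A_k)$ that comes from pairs of ports in $\Lambda^\circ$.
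\end{enumerate}
\end{definition}

A \emph{random net} $X(R)$ is defined as follows. Partition $\TT$ into a product grid of cells with sides between $R$ and $2R$. Choose one uniform candidate in each cell, independently. Keep a candidate if there is no other candidate within distance $\sqrt R$.

Given $A_k$ with $k<k_*$, put
\[
R_1=L_k^{400},\qquad R_2=R_1^{26},\qquad R_3=R_2^{26},\qquad r_j=\sqrt{R_j},
\]
so that $\ell_{k+1}\ge R_3^{36}$. Sample new independent nets $X_j=X(R_j)$. Set $P_0=A_k$ and
\[
P_j=\{a\in P_{j-1}\cap X_j:\ \text{no $k$-bad point lies within distance $r_j$ of $a$}\},\qquad A_{k+1}=P_3 .
\]
Whether a point is $k$-good depends only on $A_k$ and on the potential outside $A_k$. Induction on $k$ therefore gives two facts.
\begin{itemize}
\item Given all the nets, the sets $A_0,\dots,A_k$ and the potential outside $A_k$, the variables $(V_x)_{x\in A_k}$ are independent and standard Cauchy.
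\item The event $\{a\in A_k\}$ depends only on sites and cells within distance $L_k$ of $a$. Hence the events that points at mutual distances greater than $4L_k$ are $k$-good are independent.
\end{itemize}

\begin{theorem}[Induction on scales]\label{thm:ind}
If $n$ is large and $\delta\le\delta(n)$, then $\P(z\text{ is $k$-bad})\le L_k^{-9\alpha^2}$ for all $z\in\TT$ and $k\le k_*$.
\end{theorem}

The case $k=0$ is proved in Section \ref{sec:initial}. The passage from $k$ to $k+1$ is carried out in Section \ref{sec:ind}, in four steps.

\medskip\noindent\textbf{Step 1} (Screening): With ports $P_j$, the resolvent decays on the scale $R_j^6$.

\smallskip\noindent\textbf{Step 2} (Small entries): We leave the ports near $k$-bad points open and thin the others to $P_2$. The energy is almost preserved, and the transmissions from points of $P_2$ become very small.

\smallskip\noindent\textbf{Step 3} (The bad region): After a few further ports have been closed, closing the bad region has almost no effect.

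\smallskip\noindent\textbf{Step 4} (Conclusion): We thin the ports to $P_3$ and verify (G1)--(G4) at level $k+1$.

\subsection{Notations}

In Sections \ref{sec:det}--\ref{sec:ind} we fix $k$ and use the following conventions.
\begin{itemize}
\item $L=L_k$, $\ell=\ell_k$, $\varepsilon=\varepsilon_k$, and good means $k$-good. The constants $c,C$ are absolute, and $L$ is large because $n$ is large.
\item $\ft=\exp(\log^2L)$. A quantity is \emph{negligible} if it is $O(\exp(-c\log^3L))$. Multiplication by $\ft^C$ preserves this property. We write $x\prec y$ if $x\le(\log L)^Cy$.
\item A statement holds \emph{with high probability} (w.h.p.) if the probability that its hypotheses hold and its conclusion fails is at most $\exp(-c\log^2L)$. We may combine $L^C$ such statements.
\item $\Omega_0$ is a cube $\Lambda(z,L_{k+1})$ if $k<k_*$, and $\Omega_0=\TT$ if $k=k_*$. In both cases $|\Omega_0|\le L^C$.
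\item For a cube, $\Xi$ is the event that there are bad points $z_1,\dots,z_I$, with $I\le2\alpha$, such that every bad point of $\Lambda(z,2L_{k+1})$ is within distance $4L$ of one of them. For the torus, $\Xi$ is the event that there are no bad points. We always work on $\Xi$.
\end{itemize}

\section{Resolvent and network estimates}\label{sec:det}

\subsection{Locality of the resolvent}

Let $\cW$ be the event that $|V_x|\le\ft$ on $\Omega_0$, and that $\|G(\Omega,\emptyset)\|\le\ft$ for $\Omega=\Omega_0$ and for all rectangles $\Omega\subset\Omega_0$. Wegner's estimate \cite{We} for independent potentials with bounded densities states that $\P(\|G(\Omega,\emptyset)\|>\ft)\le C|\Omega|/\ft$. Thus $\cW$ holds w.h.p. On $\cW$,
\begin{equation}\label{apriori}
\|G(\Omega,O)\|\le9\ft^4\qquad\text{for every set of ports }O .
\end{equation}
To see this, let $H(\Omega,O)\psi=\phi$ with $\|\phi\|=1$. Taking imaginary parts gives $\|\one_O\psi\|^2\le\|\psi\|$. Since $H(\Omega,\emptyset)\psi=\phi+(V+i)\one_O\psi$, we obtain $\|\psi\|\le\ft(1+2\ft\|\psi\|^{1/2})$, which implies \eqref{apriori}. We never condition on $\cW$; it is used only in deterministic implications.

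We say that $(\Omega,O)$ has \emph{decay length} $\rho$ if $|G(\Omega,O)_{xy}|\le\ft^5e^{-|x-y|/\rho}$ for all $x,y$.

\begin{lemma}\label{lem:local}
The following statements hold on $\cW$, with $G=G(\Omega,O)$ and $\rho\ge L$.
\begin{enumerate}[(a)]
\item Suppose each $x\in\Omega$ lies in a set $Y\subset\Lambda(x,\rho/2)$ such that $G_{xy}$ is negligible whenever $y$ is within distance $W$ of both $Y$ and $\Omega\setminus Y$. Then $(\Omega,O)$ has decay length $\rho$.
\item Suppose $(\Omega,O)$ has decay length $\rho$, and let $G'=G(\Omega,O\setminus\cH)$ with $\cH\subset O$. If $x\in Y$, and $\{y\}\cup(\cH\setminus Y)$ is at distance at least $d\rho$ from $Y$, then $|G'_{xy}|\le\ft^Ce^{-d}$.
\item Let $x$ be good, $\Lambda=\Lambda(x,L)$ and $a\in\Lambda^\circ\cap\Omega$. Then the $a$-th columns of $G(\Omega,A_k)$ and $G(\Omega\cap\Lambda,A_k)$ differ negligibly.
\end{enumerate}
\end{lemma}

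\begin{proof}
(a) For $y\notin Y$ we have $G_{xy}=(G[H,\one_Y]G)_{xy}$. Hence $|G_{xy}|\le e^{-1}\max_{|x'-x|\le\rho}|G_{x'y}|$. Iterate this bound and use \eqref{apriori}.

(b) Let $G''$ be obtained by closing only $\cH\cap Y$. Then
\[
G''_{xy'}=G_{xy'}-\sum_{h\in\cH\cap Y}G''_{xh}(V_h+i)G_{hy'},\qquad G'_{xy}=G''_{xy}-\sum_{h\in\cH\setminus Y}G''_{xh}(V_h+i)G'_{hy}.
\]
The first identity bounds $G''_{xy'}$ for all $y'\in\{y\}\cup(\cH\setminus Y)$, and the second gives the claim.

(c) Let $\psi$ be the column of the smaller system and $\chi=\one_{\Lambda(a,2\ell)}$. Then $H(\Omega,A_k)\chi\psi=\delta_a+[H,\chi]\psi$. By (G1), both $[H,\chi]\psi$ and $(1-\chi)\psi$ are negligible. Now apply \eqref{apriori}.
\end{proof}

\subsection{Gluing of good boxes}

\begin{lemma}\label{lem:glue}
Let $\Omega_0$ be a cube, and let $Z\subset\Omega_0$ contain all its points within distance $20L$ of $\{z_1,\dots,z_I\}\cup\Omega_0^c$. Let $g$ be a function on $A_k\cap\Omega_0$, and let $\Phi_0:Z\to\mathbb R$ agree with $g$ on $A_k\cap Z$. On $\cW$ there is $F:\Omega_0\to\mathbb R$, equal to $g$ on the ports and to $\Phi_0$ on the boundary sites, such that
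\begin{equation}\label{glue}
(\sigma_k-L^{-1/2})D_{\Omega_0}(F)\le\cE(g)+2D_Z(\Phi_0).
\end{equation}
Here $\cE$ is the energy of $(\Omega_0,A_k)$. For $\Omega_0=\TT$ the same holds with $Z=\emptyset$.
\end{lemma}

\begin{proof}
Let $F$ minimize $D_{\Omega_0}$ under the stated constraints. Let $Z^-$ be the set of points of $\Omega_0$ within distance $10L$ of $\{z_i\}\cup\Omega_0^c$. Put $\Phi=\Phi_0$ on $Z^-$ and $\Phi=F$ elsewhere. Every point $x$ of the interface is good, so $F-\Phi_0$ vanishes at a port in $\Lambda(x,\ell)\subset Z$. Hence $(F-\Phi_0)_x^2\le3\ell D_{\Lambda(x,\ell)}(F-\Phi_0)$. Summing over the interface gives
\begin{equation}\label{crude}
D_{\Omega_0}(\Phi)\le C\ell^4\big(D_{\Omega_0}(F)+D_Z(\Phi_0)\big).
\end{equation}

Take a regular array of adjacent cubes of radius $L$, translated uniformly at random. On the torus the array may leave strips of width $O(L)$ uncovered. Call a cube active if it lies in $\Omega_0$ and its center is good. The other cubes meet $\Omega_0$ only inside $Z^-$. In each active cube replace $\Phi$ by the function given by (G4). The result satisfies the constraints, so its Dirichlet form is at least that of $F$.

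By Lemma \ref{lem:local}(c), the terms $\cE^\circ$ add up to at most $\cE(g)+L^{-1}D_{\Omega_0}(\Phi)$. A given edge lies in a boundary layer, or in no cube, with probability $O(\ell/L)$. Averaging over the translation, we obtain
\[
\sigma_kD_{\Omega_0}(F)\le\cE(g)+D_Z(\Phi_0)+C\ell^{11}L^{-1}D_{\Omega_0}(\Phi).
\]
Together with \eqref{crude} and $\ell=L^{1/100}$, this proves \eqref{glue}.
\end{proof}

\subsection{Comparison of networks}

For a function $g$ on a set of ports in $\Omega_0$, define
\[
\cD(g)=\min\{D_{\Omega_0}(\Phi):\ \Phi=g\text{ on that set}\}.
\]
Restricting $g$ to fewer ports can only decrease $\cD(g)$. The key use of three dimensions is the Sobolev inequality
\begin{equation}\label{sob}
\|\Phi-\langle\Phi\rangle_Y\|_{\ell^6(Y)}^2\le CD_Y(\Phi),
\end{equation}
where $Y$ is a cube or $\TT$, and $\langle\Phi\rangle_Y$ is the average over $Y$.

In every application there is a set $O_*$ of at least $L^\alpha$ ports that is never closed. Let $\bar g$ be the average of $g$ over $O_*$. By \eqref{sob}, the minimizer $\Phi$ satisfies $|\bar g-\langle\Phi\rangle_{\Omega_0}|^2\le CL^{-\alpha/3}\cD(g)$. H\"older's inequality then gives, for all weights $\mu\ge0$,
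\begin{equation}\label{holder}
\sum_b\mu_b(g_b-\bar g)^2\le C\big(\|\mu\|_\infty^{1/3}\|\mu\|_1^{2/3}+L^{-\alpha/3}\|\mu\|_1\big)\cD(g).
\end{equation}

\begin{definition}[Domination]
A network $\cE'$ on $O'\subset O$ dominates a network $\cE$ on $O$ with error $\eta$ if every $g$ on $O'$ has an extension $\tilde g$ to $O$ such that
\[
\cE(\tilde g)\le(1+\eta)\cE'(g)+\eta\,\cD(\tilde g).
\]
\end{definition}

Dominations can be composed. If the errors have sum $\eta\le1$, the composition has error $C\eta$.

\begin{definition}[Closable sets]
Let $L^{-C}\le\varphi\le\eta\le L^{-c}$. A set $\cC$ of ports, disjoint from $O_*$, is $(\eta,\varphi)$-closable if:
\begin{enumerate}[(C1)]
\item $|S_{xx}|\le2/5$ and $\max_bT_{xb}\le\eta$ for all $x\in\cC$;
\item $\cD(g)\le10\sigma_0^{-1}\cE(g)$ for all $g$ supported in $\cC$;
\item for all $g$ supported in $\cC$ and all $p=g\one_{\cC'}$ with $\cC'\subset\cC$,
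\[
\cE(g)\ge\sum_x\tau_xp_x^2-\eta\|p\|_2^2-\eta\varphi\|p\|_1^2 .
\]
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:closable}
Let $L^{-10}\le\eta\le L^{-c}$. If (C2) holds, and (C1) holds with $2\eta^{10}$ in place of $\eta$, then $\cC$ is $(\eta,\eta)$-closable.
\end{lemma}

\begin{proof}
Since $\cE(|g|)\le\cE(g)$, we may assume $g\ge0$. We have $\cE(g)\ge2\cE(g,p)-\cE(p)$ and $\cE(p)\le\sum\tau_xp_x^2$. Therefore
\begin{equation}\label{basic}
\sum_x\tau_xp_x^2\le\cE(g)+2\langle p,Tg\rangle .
\end{equation}
As $\bar g=0$, \eqref{holder} and (C2) give $(Tg)_x^2\le C\eta^{10/3}\cE(g)$ for $x\in\cC$. Thus $2\langle p,Tg\rangle\le\eta\cE(g)+\eta^2\|p\|_1^2$, and (C3) follows.
\end{proof}

\section{Analysis of the closing flow}\label{sec:flow}

Let $\cC$ be closable, and suppose that its potentials are independent standard Cauchy variables, given the current network. We close ports of $\cC$ in \emph{rounds}. At the start of a round we choose a set $\cH$ of remaining ports of $\cC$, as a function of the past. We then close the ports of $\cH$ in a uniformly random order. For each open port $a$, define
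\[
q_a=\sum_{x\in\cC,\ x\text{ open}}T_{ax}^2 ,
\]
and let $Q_a$ be the value of $q_a+\varphi$ at the start of the current round.

\begin{proposition}\label{prop:flow}
Let $\cC$ be $(\eta,\varphi)$-closable, and suppose the number of rounds is bounded by an absolute constant. Then the following statements hold w.h.p.
\begin{enumerate}[(a)]
\item The final network dominates the initial one with error $C\eta^{1/8}$.
\item In every round, $Q_a\le C\eta$, and the change of $S_{ab}$ satisfies $|\Delta_{ab}|^2\prec(Q_aQ_b)^{1/2}$. This includes $a=b$.
\item At the end of a round, $q_a\le8\sum_{x\in\cC\setminus\cH}T_{ax}^2+\eta^{1/9}Q_a$, where the sum is evaluated at the start of that round.
\end{enumerate}
\end{proposition}

We use Freedman's inequality in the matrix form of \cite{Tr}. Let $M_t$ be a martingale of self-adjoint $d\times d$ matrices with $M_0=0$ and increments $X_j$ of norm at most $r$. Then
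\begin{equation}\label{freedman}
\P\Big(\exists t:\ \|M_t\|\ge u,\ \Big\|\sum_{j\le t}\E_{j-1}X_j^2\Big\|\le v\Big)\le2d\exp\Big(-\frac{u^2}{2v+2ru/3}\Big).
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:flow}]
Let $t$ count the closed ports, and let $\cC_t$ be the open part of $\cC$. Let $h_t$ be the number of ports still to be closed in the current round. Then $\sum_t1/h_t\le C\log L$. Let $\cM_t$ be the sum of the forms $\cN_x$ up to time $t$, regarded as a form on functions on the initial ports. Let $\Delta_{ab}$ be the change of $S_{ab}$ since the start of the round, and put
\[
y_a=\sum_{b\in\cC_t\setminus a}|\Delta_{ab}|^4,\qquad \mathcal Q=\cE_0+\cD .
\]
Quantities indexed by a closed port are no longer followed. We stop at the first violation of
\begin{equation}\label{stop}
|\Delta_{ab}|^2\le(\log L)^4(Q_aQ_b)^{1/2},\qquad |\cM_t|\le\eta^{1/8}\mathcal Q,\qquad y_a\le Q_a .
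\end{equation}
All estimates below concern the stopped process, including its last step.

\emph{Consequences of \eqref{stop}.} Initially $Q_a\le2\eta$ for every $a$, by (C1). Within a round, $q_a\le8Q_a+8y_a\le16Q_a$. Hence $Q_a\le C\eta$ in all rounds. It follows that $T_{xb}\prec\eta$ for $x\in\cC_t$, that $|\zeta|\le2$, and that $|\tau_x(t)-\tau_x(0)|\prec\eta^{1/2}$.

By \eqref{closeS}, $\cE_t\le\cE_0+\cM_t\le2\mathcal Q$. Given $g$ on the ports open at time $t$, extend it by setting $g_x=m_x(g)$ in the reverse order of closing. For this extension,
\begin{equation}\label{back}
\cE_t(g)=\cE_0(\tilde g)+\cM_t(\tilde g).
\end{equation}
If $p$ is supported in $\cC_t$, then $\tilde p$ is supported in $\cC$. By (C2), $\cE_t(p)\ge(1-C\eta^{1/8})\cE_0(\tilde p)$. Since $\cE_t(p)=\sum\tau_x(t)p_x^2-\langle p,T(t)p\rangle$, condition (C3) with $\cC'=\cC_t$ gives
\begin{equation}\label{small}
\langle p,T(t)p\rangle\le C\eta^{1/8}\|p\|_2^2+\eta\varphi\|p\|_1^2 .
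\end{equation}

\emph{The entries.} The increment $\zeta S_{ax}S_{xb}$ of $\Delta_{ab}$ has mean zero and size at most $C(Q_aQ_b)^{1/4}$. Its conditional variance is at most
\[
\frac4{h_t}\sum_{x\in\cC_t}T_{ax}T_{xb}\le\frac C{h_t}(Q_aQ_b)^{1/2}.
\]
By \eqref{freedman}, w.h.p.\ the first condition in \eqref{stop} is never violated.

\emph{The energy.} Regard $\cN_x$ as a self-adjoint operator on functions modulo constants, with inner product $\mathcal Q$. By \eqref{holder}, $\cV_x\le\kappa\mathcal Q$ with $\kappa\prec\eta^{1/3}$. Then \eqref{noise} gives
\[
\|\cN_x\|\le4\kappa,\qquad \mathcal Q(\cN_xg)\le16\kappa\,\cV_x(g).
\]
Moreover, $\sum_x\cV_x\le2\cE_t\le4\mathcal Q$. Averaging over the choice of $x$ yields $\|\E_t\,\cN_x^2\|\le64\kappa/h_t$. By \eqref{freedman}, $\|\cM_t\|\prec\eta^{1/6}$ w.h.p. So the second condition is never violated.

\emph{The fourth moments.} We use
\[
|\Delta+e|^4\le|\Delta|^4+4|\Delta|^2\re(\bar\Delta e)+C\big(|\Delta|^2|e|^2+|e|^4\big).
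\]
It shows that closing $x$ increases $y_a$ by at most $Y_1+CY_2$, where
\[
Y_1=4\re\Big[\zeta S_{ax}\sum_{b\ne x}S_{xb}\phi_b\Big],\qquad Y_2=\sum_{b\in\cC_t\setminus a}\big(T_{ax}T_{xb}|\Delta_{ab}|^2+T_{ax}^2T_{xb}^2\big),
\]
and $\phi_b=|\Delta_{ab}|^2\bar\Delta_{ab}\one(b\in\cC_t\setminus a)$. By \eqref{stop},
\[
T_{ax}\le4Q_a^{1/2},\qquad |\Delta_{ab}|^2\prec(\eta Q_a)^{1/2},\qquad \|\phi\|_2^2\prec\eta^{1/2}Q_a^{3/2}.
\]
Unitarity of $S$ gives $\sum_x|\sum_{b\ne x}S_{xb}\phi_b|^2\le4\|\phi\|_2^2$. Thus $Y_1$ has mean zero, $|Y_1|\prec\eta^{1/4}Q_a$, and $\E_tY_1^2\prec\eta^{1/2}Q_a^2/h_t$.

Next, $0\le Y_2\prec\eta^{1/2}Q_a$. Apply \eqref{small} to the nonnegative vector $p_b=T_{ab}+|\Delta_{ab}|^2$ on $\cC_t\setminus a$, which has $\|p\|_1\le5$ and $\|p\|_2^2\le CQ_a$. This gives $\E_tY_2\prec\eta^{1/8}Q_a/h_t$. Applying \eqref{freedman} to the sums of $Y_1$ and of $Y_2-\E_tY_2$, we conclude that $y_a\prec\eta^{1/8}Q_a$ w.h.p.

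Therefore w.h.p.\ the process is never stopped, which proves (b). Part (a) follows from \eqref{back}. Part (c) follows from the bound on $y_a$ and $|S+\Delta|^4\le8|S|^4+8|\Delta|^4$.
\end{proof}

\section{The induction on scales}\label{sec:ind}

Assume Theorem \ref{thm:ind} at level $k<k_*$, and let $\Omega_0=\Lambda(z,L_{k+1})$. If $\Xi$ fails, then $\Lambda(z,2L_{k+1})$ contains $2\alpha$ bad points at mutual distances greater than $4L$. By independence,
\begin{equation}\label{PXi}
\P(\Xi^c)\le\big((5L^\alpha)^3L^{-9\alpha^2}\big)^{2\alpha}\le\tfrac12L_{k+1}^{-9\alpha^2}.
\end{equation}
It remains to prove that, on $\Xi$, the point $z$ is $(k+1)$-good w.h.p.

Choose $j\in\{1,\dots,2\alpha+1\}$ so that no $z_i$ is within distance $3R_3$ of the boundary of $\Lambda'=\Lambda(z,L_{k+1}-10jR_3)$. Let $\Lambda''$ be the concentric cube whose radius is smaller by $R_3$. Define
\[
Z_{\rm out}=\Omega_0\setminus\Lambda',\qquad Z_{\rm bad}=\bigcup_{z_i\in\Lambda''}\Lambda(z_i,20L),\qquad Z=Z_{\rm out}\cup Z_{\rm bad}.
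\]
Put $B=A_k\cap Z_{\rm bad}$ and $O_*=A_k\cap Z_{\rm out}$. Then $|B|\le L^4$, and $|O_*|\ge L^\alpha$ by (G2). We pass through the port sets
\[
O_0=A_k\cap\Omega_0,\quad O_1=O_0\cap(Z\cup P_1),\quad O_2=O_0\cap(Z\cup P_2),\quad O_3=(O_2\setminus\Lambda'')\cup(P_3\cap\Lambda'').
\]
Write $S^{(j)},T^{(j)},\cE^{(j)}$ for the network of $(\Omega_0,O_j)$. These objects do not depend on the order in which the ports are closed.

\subsection{Proof of Theorem \ref{thm:ind}, step 1}

\begin{lemma}[Screening]\label{lem:screen}
Let $\Omega\subset\Omega_0$ be a rectangle and $R\in\{R_1,R_2,R_3\}$. Let $O\subset A_k\cap\Omega$ be determined by the level-$k$ information and the nets preceding $X=X(R)$. Suppose $(\Omega,O)$ has decay length $\rho\in[L,\sqrt R]$. Let $O'\subset O$ be such that the event $\{a\in O'\}$ depends only on that information and on $\one(a\in X)$. Assume that $O'$ contains all points of $O\cap X$ at distance more than $R$ from $\{z_i\}$. Then w.h.p.\ $(\Omega,O')$ has decay length $R^6$.
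\end{lemma}

\begin{proof}
Fix $x\in\Omega$. Let $Y_j$ be the block of $(6j+1)^3$ cells centered at the cell of $x$. At stage $j$ we reveal the candidates in $Y_j$. Call a port \emph{settled} if these candidates determine whether it belongs to $X$, and close all settled ports outside $O'$. Let $\psi_j$ be the $x$-th column of the resulting resolvent, and let $M_j$ be its squared norm on the unsettled ports.

All settled ports lie within distance $\sqrt R$ of $Y_j$. All ports within distance $R$ of $Y_j$ are settled at stage $j+1$. An unsettled port has no other revealed candidate within distance $\sqrt R$. It therefore belongs to $X$ with conditional probability at least $\frac12(2R)^{-3}$.

By Lemma \ref{lem:local}(b), on $\cW$ the squared norm of $\psi_j$ on the sites at distance more than $R$ from $Y_j$ is at most $e^{-\sqrt R/2}$. If this bound ever fails, we set $M$ to zero from that stage on.

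In passing to stage $j+1$, we first reveal the new candidates and discard the mass on the newly settled ports of $O'$. By \eqref{super}, closing the other newly settled ports does not increase the remaining mass in expectation. Hence $M_j$ is a supermartingale, starting from at most $\ft^C$. At all but $4\alpha$ stages, no unsettled port within distance $R$ of $Y_j$ is within distance $R$ of $\{z_i\}$. At such a stage,
\[
\E_jM_{j+1}\le\Big(1-\frac1{16R^3}\Big)M_j+e^{-\sqrt R/2}.
\]
By Markov's inequality, $M_j$ is negligible w.h.p.\ for $j=R^4$.

On $\cW$, the resolvent identity shows that closing the rest of $O\setminus O'$ changes the column by at most $\ft^CM_j^{1/2}$. Thus $G(\Omega,O')_{xy}$ is negligible for $|x-y|\ge8R^5$. Lemma \ref{lem:local}(a) completes the proof.
\end{proof}

For each $x\in\Omega$, choose a cube centered at $x$, with radius between $L$ and $L^2/2$, such that all points of $\Omega$ within distance $W$ of its boundary are good. By (G1), the symmetry of $G$ and Lemma \ref{lem:local}(a),(c), the system $(\Omega,A_k)$ has decay length $L^2$ on $\cW$. Three applications of Lemma \ref{lem:screen} now show that w.h.p., for $j=1,2,3$ and all rectangles $\Omega\subset\Omega_0$,
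\begin{equation}\label{decay}
(\Omega,P_j)\ \text{ and }\ (\Omega_0,O_j)\ \text{ have decay length }\rho_j=R_j^6 .
\end{equation}

\subsection{Proof of Theorem \ref{thm:ind}, step 2}

From now on we condition on the nets. Put $P=P_2\cap\Lambda''$. We prove that w.h.p.
\begin{equation}\label{step2}
\begin{gathered}
\cE^{(2)}\text{ dominates }\cE^{(0)}\text{ with error }C\varepsilon^{1/720},\\
|S^{(2)}_{aa}|\le b_k+\varepsilon^{1/200}\quad\text{and}\quad\max_bT^{(2)}_{ab}\le L^{-150}\qquad\text{for all }a\in P.
\end{gathered}
\end{equation}

\emph{From $O_0$ to $O_1$.} Every $x\in O_0\setminus Z$ is good, and $\Lambda(x,L)\subset\Omega_0$. By Lemma \ref{lem:local}(c), its row satisfies (G3) up to a negligible error. Lemma \ref{lem:glue} with $\Phi_0=0$ gives
\begin{equation}\label{dir}
\cD(g)\le3\sigma_0^{-1}\cE^{(0)}(g)\qquad\text{for $g$ supported in }O_0\setminus Z .
\end{equation}
By Lemma \ref{lem:closable}, $O_0\setminus O_1$ is $(\eta_1,\eta_1)$-closable with $\eta_1=\varepsilon^{1/10}$. Proposition \ref{prop:flow} shows that $\cE^{(1)}$ dominates $\cE^{(0)}$ with error $C\varepsilon^{1/80}$, and that $|S^{(1)}_{ab}-S^{(0)}_{ab}|^2\prec\eta_1$.

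\emph{A better constant in (C3).} Let $g\ge0$ be supported in $O_0\setminus Z$, and let $\Phi$ be the minimizer defining $\cD(g)$. For $a\in P_1\cap\Lambda'$, the cubes $\Lambda_a=\Lambda(a,r_1/3)$ are disjoint and lie in $\Omega_0$. Since $\bar g=0$, \eqref{sob} gives $\langle\Phi\rangle_{\Lambda_a}^2\le C\cD(g)/r_1$. The row $T^{(0)}_{a\cdot}$ is negligible outside $\Lambda_a$, and its $\ell^{6/5}$ norm is at most $C\varepsilon^{1/6}$. Using \eqref{sob} in $\Lambda_a$, we get
\[
(T^{(0)}g)_a\le C\varepsilon^{1/6}D_{\Lambda_a}(\Phi)^{1/2}+Cr_1^{-1/2}\cD(g)^{1/2}.
\]
Let $p$ be the restriction of $g$ to a subset of $P_1\cap\Lambda'$. By \eqref{dir},
\[
\langle p,T^{(0)}g\rangle\le C\big(\varepsilon^{1/6}\|p\|_2+r_1^{-1/2}\|p\|_1\big)\cE^{(0)}(g)^{1/2}.
\]
Inserting this in \eqref{basic} and recalling that $r_1=L^{200}$, we find
\[
\cE^{(0)}(g)\ge\sum_x\tau^{(0)}_xp_x^2-2\eta_1\|p\|_2^2-L^{-199}\|p\|_1^2 .
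\]
As before, the restriction $g\ge0$ can be removed. Apply this bound and \eqref{dir} to the extensions given by the domination. It follows that $O_1\setminus O_2$ is $(\eta_2,L^{-198})$-closable in the network $S^{(1)}$, where $\eta_2=\varepsilon^{1/90}$.

\emph{From $O_1$ to $O_2$.} Proposition \ref{prop:flow} with one round gives all of \eqref{step2} except the bound on $T^{(2)}$. For that bound, fix $a\in P$ and $b\in O_2\setminus a$. By construction, $|a-b|\ge r_2/2$. We close $O_1\setminus O_2$ in an order adapted to this pair. In each of the first $m$ rounds, take
\[
\cH=\{x\in O_1\setminus O_2\text{ open}:\ T_{ax}+T_{bx}\ge L^{-151}\}.
\]
By Proposition \ref{prop:flow}(c), such a round replaces $q_a$ by at most $8L^{-151}+\eta_2^{1/9}(q_a+L^{-198})$, and likewise for $q_b$. Choose the absolute constant $m$ so that $\eta_2^{m/9}\le L^{-151}$. After $m$ rounds, $q_a,q_b\le10L^{-151}$.

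We claim that the ports closed in the first $j\le m$ rounds lie within distance $j\rho_1^2$ of $a$ or of $b$. Suppose this holds for $j$. Since $r_2=R_1\rho_1^2$, we can apply \eqref{decay} and Lemma \ref{lem:local}(b) with $Y=\Lambda(a,j\rho_1^2)$. This shows that row $a$ is negligible outside $\Lambda(a,(j+1)\rho_1^2)$. The same holds for $b$, so the claim follows for $j+1$. In particular, $S_{ab}$ is still negligible after $m$ rounds.

In a last round we close all remaining ports of $O_1\setminus O_2$. Proposition \ref{prop:flow}(b) gives $T^{(2)}_{ab}\prec L^{-151}$. A union bound over the pairs $(a,b)$ completes the proof of \eqref{step2}.

\subsection{Proof of Theorem \ref{thm:ind}, step 3}

\begin{lemma}[Closing the bad region]\label{lem:heal}
With high probability one can close an adaptively chosen subset of $P\setminus P_3$, and then all of $B$, so that the following holds.
\begin{enumerate}[(a)]
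\item The resulting network dominates $\cE^{(2)}$ with error $CL^{-1}$, by extensions that equal $\bar g$ on $B$.
\item In the rows of the remaining ports of $P$, each entry of $S$ changes by at most $CL^{-15}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For the current network, let $U$ be the block of $S$ with rows outside $B$ and columns in $B$. Denote its rows by $U_y$, and put
\[
\vartheta=\ft^{-20},\qquad \Gamma=U^*U+\vartheta,\qquad \lambda_y=U_y\Gamma^{-1}U_y^* .
\]
Then $\sum_y\lambda_y\le|B|\le L^4$. A \emph{trial} closes the set $\cH=\{y:\lambda_y\ge L^{-30}\}$, which has at most $L^{34}$ elements. The trial is successful if the new matrix satisfies $\Gamma'\ge\Gamma/2$. We perform trials until the first success, but at most $L^{10}$ of them. We also stop if $\cH\not\subset P\setminus P_3$.

\emph{The trials have little effect.} For $y\in\cH$ we have $\|U_y\|^2\ge\vartheta L^{-30}$, which is not negligible. On $\cW$ and \eqref{decay}, Lemma \ref{lem:local}(b) shows that $y$ is within distance $\rho_2^2$ of $B$ or of a port closed in an earlier trial. Thus $y$ is within distance $L^{10}\rho_2^2+20L<r_3$ of some $z_i\in\Lambda''$, and so $y\in P\setminus P_3$. Hence w.h.p.\ the last stopping rule is never used.

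At most $L^{44}$ ports are closed in all. As long as the off-diagonal entries in the rows of $P$ are at most $2L^{-75}$, each closing changes any entry by at most $8L^{-150}$. By \eqref{step2} and induction, the total change of an entry is at most $8L^{-106}$. By \eqref{noise} and \eqref{holder}, each closing is a domination with error $CL^{-50}$. The total error is $CL^{-6}$.

\emph{Some trial is successful.} The bounds just obtained give $\|S_{\cH\cH}\|\le1/2$. By \eqref{closeset}, a trial transforms the remaining rows by
\begin{equation}\label{rows}
U'_y=U_y+S_{y\cH}\,\mathsf X\,U_\cH,\qquad \|\mathsf X\|\le2 .
\end{equation}
Hence $\mathsf Y=\Gamma^{-1/2}\Gamma'\Gamma^{-1/2}$ satisfies $0<\mathsf Y\le9$. Applying \eqref{super} to the linear combinations of the columns of $U$ shows that the conditional expectation of $\mathsf Y$ is at most the identity. If the trial fails, $\mathsf Y$ has an eigenvalue below $1/2$, so that
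\[
\log\det \mathsf Y\le\tr(\mathsf Y-1)-\tfrac1{10}.
\]
Since $\vartheta\le\Gamma\le2$, the sum of $\log\det \mathsf Y$ over all trials is at least $-L^5$. Thus $L^{10}$ failures would force $\sum\tr(\mathsf Y-1)\ge L^{10}/20$. This sum is a supermartingale with increments bounded by $8L^4$. By Azuma's inequality, the probability of this event is at most $e^{-cL^2}$.

After a successful trial, \eqref{rows} and $\|U_\cH\Gamma^{-1/2}\|\le1$ give
\begin{equation}\label{lev}
\lambda_y\le2\big(L^{-15}+2\|S_{y\cH}\|\big)^2\le3L^{-30}\qquad\text{for all open }y\notin B .
\end{equation}

\emph{Closing $B$.} Let $S_\circ$ be the block of $S$ outside $B$. By the resolvent identity, closing $B$ replaces it by $S_\circ+\Delta$, where
\[
\Delta=U\mathsf XU^\top,\qquad \mathsf X=\tfrac i2\big(v-vG'_{BB}v\big),\qquad v=\diag(V_x+i)_{x\in B},
\]
and $G'$ is the new resolvent. On $\cW$ we have $\|\mathsf X\|\le\ft^7$. Also $\|\Delta\|\le2$, by unitarity. The $y$-th row of $\Delta$ is
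\[
U_y\Gamma^{-1}U^*\Delta+\vartheta\,U_y\Gamma^{-1}\mathsf XU^\top ,
\]
and so has norm at most $3\lambda_y^{1/2}$. With \eqref{lev}, this proves (b).

Extend $g$ by the value $\bar g$ on $B$, and let $\sF=\diag(g-\bar g)$. By \eqref{holder} and \eqref{lev},
\[
\|\sF\|^2\le C\cD(g),\qquad \|\sF\Delta\|_\HS^2\le9\sum_y\lambda_y(g_y-\bar g)^2\le CL^{-7}\cD(g).
\]
The matrix $\Delta$ has rank at most $|B|$. By \eqref{trace}, the energy therefore changes by at most
\[
2|\tr(\sF\Delta\sF S_\circ^*)|+|\tr(\sF\Delta\sF\Delta^*)|\le2|B|^{1/2}\|\sF\|\|\sF\Delta\|_\HS+\|\sF\Delta\|_\HS^2\le L^{-1}\cD(g).
\]
This proves (a).
\end{proof}

\subsection{Proof of Theorem \ref{thm:ind}, step 4}

Let $\cC$ be the part of $P\setminus P_3$ that is still open. Its potentials have not been revealed. If $g$ is supported in $\cC$, then $\bar g=0$, so its extension to $O_0$ vanishes on $Z$. Thus (C2) follows from \eqref{dir} and the dominations of Steps 2 and 3. The rows of $\cC$ satisfy $T_{xb}\le CL^{-30}$. By Lemma \ref{lem:closable}, $\cC$ is $(L^{-2},L^{-2})$-closable. Closing it leaves the ports $O_3$. By Proposition \ref{prop:flow}, w.h.p.
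\begin{equation}\label{step4}
\begin{gathered}
\cE^{(3)}\text{ dominates }\cE^{(0)}\text{ with error }C\varepsilon^{1/720},\text{ by extensions equal to $\bar g$ on }B,\\
|S^{(3)}_{aa}|\le b_k+2\varepsilon^{1/200}\quad\text{and}\quad\max_bT^{(3)}_{ab}\prec L^{-2}\qquad\text{for all }a\in P_3\cap\Lambda''.
\end{gathered}
\end{equation}
We now verify that $z$ is $(k+1)$-good. Condition (G1) follows from \eqref{decay}.

By (G2) at level $k$, the cube $\Lambda(z,\ell_{k+1})$ contains $R_3^{20}$ points of $A_k$ that are at distance at least $10R_3$ from each other and from $\{z_i\}$. They belong to $X_1\cap X_2\cap X_3$ independently, each with probability at least $cR_3^{-9}$. Hence (G2) holds w.h.p.\ over the nets.

The sets $O_3$ and $A_{k+1}$ agree on $\Lambda''$. By \eqref{decay} and the resolvent identity, the columns of $G(\Omega_0,O_3)$ and $G(\Omega_0,A_{k+1})$ indexed by the core $\Omega_0^\circ$ differ negligibly. Since $\varepsilon_{k+1}=L^{-1}$, (G3) follows from \eqref{step4}.

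Finally, let $\Phi:\Omega_0\to\mathbb R$. Let $g$ be its restriction to $O_3$, and let $\tilde g$ be the extension in \eqref{step4}. Apply Lemma \ref{lem:glue} to $\tilde g$, with $\Phi_0=\Phi$ on $Z_{\rm out}$ and $\Phi_0=\bar g$ on $Z_{\rm bad}$. The resulting function $F$ equals $\Phi$ on $A_{k+1}\cap\Omega_0\subset O_3$ and on the boundary sites. Since $\cD(\tilde g)\le D_{\Omega_0}(F)$, we obtain
\[
(\sigma_k-C\varepsilon^{1/720})D_{\Omega_0}(F)\le\cE^{(3)}(\Phi)+2D_{Z_{\rm out}}(\Phi).
\]
We split $\cE^{(3)}(\Phi)$ into three parts.
\begin{itemize}
\item Pairs inside the core contribute $\cE^\circ(\Phi)$, up to a negligible multiple of $D_{\Omega_0}(\Phi)$.
\item Pairs at distance greater than $\ell_{k+1}$ contribute a negligible multiple of $D_{\Omega_0}(\Phi)$, by \eqref{decay}.
\item Each remaining pair has an endpoint $a$ outside the core, and $(\Phi_a-\Phi_b)^2\le3\ell_{k+1}D_{\Lambda(a,\ell_{k+1})\cap\Omega_0}(\Phi)$. These pairs contribute at most $C\ell_{k+1}^4D_{\Omega_0^\partial}(\Phi)$.
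\end{itemize}
This proves (G4). Together with \eqref{PXi}, it completes the induction step. \qed

\subsection{Proof of Proposition \ref{prop:torus}}

Let $k=k_*$ and $\Omega_0=\TT$. Since $N<L^{\alpha^2}$, Theorem \ref{thm:ind} gives $\P(\Xi^c)\le4N^{-6}$. Put
\[
O_*=A_k\cap(\Omega_1\cup\Omega_2),\qquad \cC=A_k\cap(\Sigma'\cup\Sigma'').
\]
On $\Xi\cap\cW$, the set $\cC$ is $(\varepsilon^{1/10},\varepsilon^{1/10})$-closable, by Lemmas \ref{lem:local}(c), \ref{lem:glue} and \ref{lem:closable}. Let $f=\one_{\Omega_1}$, and let $\cE_*$ be the energy of $(\TT,O_*)$. By Proposition \ref{prop:flow}(a) and Lemma \ref{lem:glue}, w.h.p.\ there is a function $F$ on $\TT$ with $F=f$ on $O_*$ and
\[
D_\TT(F)\le C\cE_*(f).
\]
By (G2), the sum of $(F-f)^2$ over the points of $\Omega_1\cup\Omega_2$ at distance more than $\ell$ from $\Sigma'\cup\Sigma''$ is at most $C\ell^4D_\TT(F)$. The Poincar\'e inequality gives $\|F-\langle F\rangle_\TT\|_2^2\le CN^2D_\TT(F)$. Together these imply $D_\TT(F)\ge cN$. Therefore
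\begin{equation}\label{Estar}
\P\big(\cE_*(f)<cN\big)\le5N^{-6}.
\end{equation}

Let $\mathcal G$ be generated by the nets and by all variables on $\Sigma'\cup\Sigma''$. Given $\mathcal G$, start with the ports $\Omega_1\cup\Omega_2$. Close those in $A_0\setminus A_1$, then those in $A_1\setminus A_2$, and so on, until only $O_*$ remains. Each choice depends only on potentials that are already revealed. Hence \eqref{super} yields
\[
\E[\cE_*(f)\mid\mathcal G]\le4\|\one_{\Omega_1}G(\TT,\Omega_1\cup\Omega_2)\one_{\Omega_2}\|_\HS^2 .
\]
If the right side is less than $cN/2$, then $\P(\cE_*(f)<cN\mid\mathcal G)\ge1/2$. By \eqref{Estar}, this happens with probability at most $10N^{-6}$. \qed

\section{Auxiliary proofs and technical estimates}

\subsection{The initial scale}\label{sec:initial}

We prove Theorem \ref{thm:ind} for $k=0$. Let $\Lambda=\Lambda(z,L_0)$, and choose $\delta(n)$ so that $\delta(n)|\Lambda|\le L_0^{-9\alpha^2}$. It suffices to show that $z$ is $0$-good whenever $\Lambda\subset A_0$. In this case (G2) is trivial.

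For a rectangle $\Omega\subset\Lambda$, the matrix $H(\Omega,A_0)$ is the restriction of $-\sK-E-i$. Conjugation by the exponential of a $\mu$-Lipschitz function changes $\sK$ by at most $2\sqrt n(e^{\mu W}-1)$ in norm. Taking $\mu=(8W\sqrt n)^{-1}$ gives the Combes--Thomas bound $|G_{xy}|\le2e^{-\mu|x-y|}$. Since $\ell_0=W^2$, (G1) follows. The same bound and $|E|\le n^{-2}$ show that
\[
|S_{ab}-\mathsf s(a-b)|\le3n^{-2}\qquad\text{for }a\in\Lambda^\circ .
\]
By \eqref{adm1}, this gives (G3), and also $T_{a,a+v_j}\ge1/(20n)$ for $a\in\Lambda^\circ$.

For (G4), fix for each $j$ a shortest lattice path from $0$ to $v_j$. Let $h$ be a finitely supported antisymmetric function on the oriented edges of $\Z^3$. Let $h_j(x)$ be its sum along the translated path from $x$ to $x+v_j$. We claim that
\begin{equation}\label{curl}
\|h\|_2^2\le\frac Cn\sum_j\|h_j\|_2^2+CW^8\|\operatorname{curl}h\|_2^2 .
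\end{equation}
In Fourier variables, $\hat h_j=a_j(\bk)\cdot\hat h$ with $a_j=O(W)$ and $a_j(\bk)=v_j+O(W^2|\bk|)$. For $|\bk|\le W^{-3}$, the claim follows from the second-order expansion of \eqref{adm2} at the origin. For $|\bk|\ge W^{-3}$, write $\hat h=\lambda d+h'$, where $d=(e^{i\bk_l}-1)_{l\le3}$ and $h'\perp d$. Then $|h'|\le CW^3|d\wedge\hat h|$ and $a_j\cdot d=e^{i\bk\cdot v_j}-1$. So the claim again follows from \eqref{adm2}.

Apply \eqref{curl} to the function $h$ that equals $\nabla\Phi$ on the edges of $\Lambda(z,L_0-4\ell_0)$ and vanishes elsewhere. The paths contained in this cube contribute at most $C\cE^\circ(\Phi)$. The other paths and the curl contribute at most $CW^8D_{\Lambda^\partial}(\Phi)$. This proves (G4) with $F=\Phi$ and an absolute constant $\sigma_0$. \qed

\subsection{Proof of Theorem \ref{thm:trans}(ii)}\label{sec:upper}

We use a standard fractional moment argument \cite{AM,Ai}.

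\begin{lemma}\label{lem:fm}
Let $G=(H_0+\diag u)^{-1}$, where $\im H_0\le0$ and the $u_x$ are independent with $\im u_x\ge0$ and $\im(H_0+\diag u)\le0$. Suppose that for all $x$, all $\epsilon\ge0$ and all $p\in\mathbb C$,
\[
\sum_y|(H_0-i\epsilon)^{-1}_{xy}|^{1/4}e^{\mu|x-y|}\le a,\qquad \E\Big|\frac{u_x}{u_x-p}\Big|^{1/4}\le b\,\E|u_x-p|^{-1/4}.
\]
If $ab\le1/2$ and $G$ exists almost surely, then $\E|G_{xy}|^{1/4}\le2ae^{-\mu|x-y|}$.
\end{lemma}

\begin{proof}
By Fatou's lemma we may replace $H_0$ by $H_0-i\epsilon$, so that $G$ is bounded. As a function of $u_x$, the entry $G_{xy}$ is a constant multiple of $(u_x-p)^{-1}$ for some $p$. Hence $\E|u_xG_{xy}|^{1/4}\le b\,\E|G_{xy}|^{1/4}$. The identity $G=H_0^{-1}-H_0^{-1}uG$ then shows that $M=\max_{x,y}e^{\mu|x-y|}\E|G_{xy}|^{1/4}$ satisfies $M\le a+abM$.
\end{proof}

We also use an elementary consequence of the Cauchy--Schwarz inequality:
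\begin{equation}\label{elem}
\int_{\mathbb R}\frac{(1+|v|)^{1/4}}{|v-p|^{1/4}}\,\frac{dv}{1+v^2}\le C(1+|p|)^{-1/4},\qquad p\in\mathbb C .
\end{equation}

\emph{Frequencies with $|E|\ge E_1$.} Let $E_1\ge(4n)^8$. Take $H_0=-\sK-E-i\gamma\omega\one_\partial$ and $u=V\one_\Sigma$. The Neumann series in $\sK$ has at most $(2n)^m$ paths of length $m$. Thus the first hypothesis of Lemma \ref{lem:fm} holds with $e^{\mu W}=|E|^{1/8}$ and $a=2|E|^{-1/4}$.

Uniformly in $E$ and $w$, we have $\P(|V_x|\le2)\ge1/2$, and the density of $V_x$ is at most $C/v^2$ for $|v|\ge2$. In particular, $\E|V_x-p|^{-1/4}\ge c(1+|p|)^{-1/4}$. The second hypothesis therefore holds with an absolute constant $b$: for $|p|\ge4$ use \eqref{elem}, and for $|p|\le4$ use $|V_x|^{1/4}\le|V_x-p|^{1/4}+2$.

Fix $E_1=E_1(n)$ so that $ab\le1/2$. By unitarity, $2\gamma\omega|G_{xy}|\le1$ for $x\in\partial_1$ and $y\in\partial_2$. Hence
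\[
\E\,\cT(\omega)\le\sum_{x\in\partial_1,\,y\in\partial_2}\E\,(2\gamma\omega|G_{xy}|)^{1/4}\le CN^4\omega^{1/4}|E|^{-N/(8W)} .
\]
The integral of this bound over $\{|E|\ge E_1\}$ tends to zero as $N\to\infty$.

\emph{Frequencies with $|E|\le E_1$.} For small $w$ these form a compact subset of $(0,\infty)$. By Lemma \ref{lem:contact}, we may replace $\gamma\omega$ by $1$ at the cost of a constant factor. By \eqref{nearC}, the law of $V_x$ is $(1-\delta)\mathrm C_\fz+\delta\nu$, where $\nu\le2\mathrm C_\fz$ and $\delta=C(n)w$. Open a port with value $\bar\fz$ at each site where the Cauchy component is selected, and regard the contact sites as ports too. The resulting resolvent has the form in Lemma \ref{lem:fm}, with
\[
H_0=-\sK-E+\bar\fz\one_\Sigma-i\one_\partial,\qquad u_x=(V_x-\bar\fz)\one(x\in\Sigma\text{ is not a port}).
\]
Since $-\im H_0\ge(1+E_1^2)^{-1}$, the Combes--Thomas argument gives the first hypothesis, with $a$ and $\mu>0$ depending only on $n$. By \eqref{elem} and $\E|u_x-p|^{-1/4}\ge(1-\delta)|p|^{-1/4}$, the second holds with $b=C(n)\delta$. Thus, for small $w$,
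\[
\E\,T_{xy}\le\E\,T_{xy}^{1/8}\le Ce^{-\mu|x-y|}.
\]
Let $f$ be a $1/N$-Lipschitz function equal to $1$ on $\partial_1$ and to $0$ on $\partial_2$. After all ports in $\Sigma$ are closed, $\cE(f)$ is the transmission between the contacts. By \eqref{super},
\[
\E\,\cT(\omega)\le CN^{-2}\sum_{x,y}|x-y|^2e^{-\mu|x-y|}\le CN .
\]
Integrating over $\omega$ completes the proof. \qed

\subsection{Proof of Lemma \ref{lem:typical}}\label{sec:typical}

The vectors $\pm v_j$ are distinct with probability $1-O(n^2W^{-3})$.

For $|\bk|\ge1/W$, the mean of $1-\cos\bk\cdot v_1$ is at least $1/10$. Hoeffding's inequality on a net of $CW^3$ frequencies shows that, with probability tending to one, the empirical mean is at least $1/20$ for all such $\bk$. For $|\bk|\le1/W$ we use $1-\cos t\ge t^2/5$ on $[-3,3]$, together with the bound $n^{-1}\sum_jv_jv_j^\top\ge W^2/4$, which holds with probability tending to one. This proves \eqref{adm2}.

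For \eqref{adm1}, define on $(\mathbb R/2\pi\Z)^n$
\[
t(\theta)=\frac2{\sqrt n}\sum_j\cos\theta_j,\qquad \phi(\theta)=\frac{t(\theta)-i}{t(\theta)+i}.
\]
Under the uniform measure, $t$ converges in law to a Gaussian of variance $2$. Hence $\E(1+t^2)^{-1}\to\beta$, where $\beta=\int_0^\infty e^{-u-u^2}du=0.545\ldots$. It follows that
\[
\hat\phi(0)\to1-2\beta,\qquad 2\sqrt n\,\hat\phi(e_j)=\E[t\phi]\to-2i(1-\beta).
\]
The coefficients $\hat\phi(m)$ are invariant under signed permutations, and every $m\neq0$ has an orbit of size at least $n$. By Parseval's identity, $\sum_{m\ne0}|\hat\phi(m)|^4\le1/n$.

The numbers $\mathsf s(x)$ are the Fourier coefficients of $\bk\mapsto\phi(\bk\cdot v_1,\dots,\bk\cdot v_n)$. Consider
\[
|\mathsf s(0)-\hat\phi(0)|^2,\qquad |\mathsf s(v_j)-\hat\phi(e_j)|^2,\qquad \sum_x|\mathsf s(x)|^4 .
\]
Each of these is an average, over independent uniform frequencies $\bk^1,\bk^2,\bk^3$, of a function of the $n$ triples $(\bk^l\cdot v_j)_{l\le3}$. This function is $C$-Lipschitz in each triple. If the triples were independent and uniform, the three averages would be $0$, $0$ and $\sum_m|\hat\phi(m)|^4$.

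Given the frequencies, the triples are independent with a common law $\mu$. For $m\in\Z^3\setminus0$, the average of $|\hat\mu(m)|^2$ over the frequencies is $(2W+1)^{-3}$. By Fej\'er smoothing at degree $M=\lfloor W^{1/3}\rfloor$, the mean Wasserstein distance from $\mu$ to the uniform law is at most
\[
C\big(M^{-1/2}+M^3W^{-3/2}\big)\le CW^{-1/6}.
\]
Thus the expectations of the three quantities differ from the stated values by $O(nW^{-1/6})=O(n^{-15})$. In particular, $\E\sum_{x\ne0}|\mathsf s(x)|^4\le2/n$. Since $|1-2\beta|<1/5$ and $(1-\beta)^2>1/10$, Markov's inequality gives \eqref{adm1}. \qed

\end{document}
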